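# Mixed packing and covering in Õ(1/ε) width-independent iterations via negative mirror inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for mixed packing–covering linear programs with Õ(nnz/ε) work and Õ(1/ε) depth, independent of the width. The same algorithm takes Õ(1/ε) iterations on packing semidefinite programs, and on mixed semidefinite programs with diagonal covering constraints. It is a forward-reflected-backward method with negative inertia in the mirror space.

## 1. Problem and results

Let $P_1,\dots,P_n$ be nonzero positive semidefinite $m\times m$ matrices. Let $C_j=C_{1j}\oplus\dots\oplus C_{\ell j}\succeq0$ be block diagonal, with $i$-th block of size $r_i\le r$. Put $d=m+\sum_i r_i$ and $P(x)=\sum_jx_jP_j$, and define $C(x)$ and $C_i(x)$ likewise. The *mixed packing–covering problem* asks for
$$x\ge0,\qquad P(x)\preceq I,\qquad C(x)\succeq I. \tag{MPC}$$
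If all matrices are diagonal, this is a mixed packing–covering LP, and nnz denotes its number of nonzero entries. A bound is *width-independent* if it does not depend on the magnitudes of the entries. Õ hides powers of $\log(nd/\varepsilon)$.

### Best previous results

- **Pure LPs.** Diakonikolas and Kornowski [DK26] obtained Õ(1/ε) depth and Õ(nnz/ε) work for pure packing and pure covering LPs.
- **Mixed LPs, work.** Young [Y14] obtained Õ(nnz/ε²). Chekuri and Quanrud [CQ18] obtained Õ(nnz/ε + d/ε² + n/ε³) with randomization.
- **Mixed LPs, depth.** Mahoney, Rao, Wang and Zhang [MRWZ16] obtained Õ(1/ε³). The November 2026 overview in [DK26] reports no width-independent depth better than 1/ε². The 1/ε rate of [BSW19] loses, in both work and depth, a factor equal to the largest number of nonzeros in a constraint.
- **Packing SDPs** ($\ell=r=1$). The best iteration bound I know is Õ(1/ε²), for example from [JLT20] with Schatten exponent $\varepsilon^{-1}\log m$.
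- **Mixed SDPs.** Jain and Yao [JY12] claimed Õ(1/ε⁴) iterations for $r=1$. Jambulapati et al. [JLLPT20] claimed Õ(1/ε³) in general, up to logarithms of the width. Both proofs use monotonicity properties that fail for matrices. The arXiv version of [JLLPT20] explains this and states the polylogarithmic bound as an open problem, which [O26] reports as unresolved. I know of no valid proof even for $r=1$.

### New result

An *iteration* consists of $O(1)$ applications of $P$, $C$ and their adjoints, $O(n)$ scalar operations, and $O(1)$ matrix operations per block (products, integer powers, inverses, determinants, exponentials). We use exact real arithmetic, including exp and log.

**Theorem 1.** For every $\varepsilon_0\in(0,1]$, a deterministic algorithm returns, after
$$O\big(r\,\varepsilon_0^{-1}\log^5(nd/\varepsilon_0)\big)$$
iterations, one of the following:

- **(a)** $x\ge0$ with $P(x)\preceq(1+\varepsilon_0)I$ and $C(x)\succeq I$;
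- **(b)** $\hat Y,\hat Z\succeq0$ with $\langle\hat Y,P_j\rangle\ge\langle\hat Z,C_j\rangle$ for all $j$, and $\operatorname{tr}\hat Y<\operatorname{tr}\hat Z$.

Outcome (b) certifies infeasibility, since a solution of (MPC) would give $\operatorname{tr}\hat Z\le\langle\hat Z,C(x)\rangle\le\langle\hat Y,P(x)\rangle\le\operatorname{tr}\hat Y$.

The theorem has three consequences.

1. **Mixed LPs can be solved with Õ(nnz/ε) work and Õ(1/ε) depth**, because an iteration then has linear work and logarithmic depth.
2. **Packing SDPs can be solved in Õ(1/ε) iterations.**
3. **The Jain–Yao class can be solved in Õ(1/ε) iterations.** So can every instance with covering blocks of polylogarithmic size.

Binary search extends these bounds to $\min\{\lambda:x\ge0,\ P(x)\preceq\lambda I,\ C(x)\succeq I\}$. Indeed, if $\operatorname{tr}P_j=1$ and $\lambda_0=1/\lambda_{\min}(C(\mathbf 1))$, the optimum lies in $[\lambda_0/m,\,n\lambda_0]$.

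For LPs the algorithm accesses the input only through matrix–vector products. Deterministic algorithms of this kind need $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ products already on pure covering LPs of size poly(1/ε) [DK26]. Our count is therefore optimal in that model up to logarithmic factors.

I do not remove the factor $r$, so the question of [JLLPT20] remains open for large noncommuting covering blocks. For SDPs I claim an iteration bound, not nearly linear work.

### Method and credit

The key idea comes from Wang, Themelis, Ou and Wang [WTOW22], who study nonconvex minimization. They add a *negative* inertial term in the mirror space to the forward-reflected-backward method [MT20]. The three-point identity then controls the reflected term without any norm, through a merit function of two consecutive iterates.

We transfer this to a saddle-point problem, with inertia $-1/3$. Here the inertia has a second effect: it makes the linear cost in every backward step *nonnegative*. This lets us compute that step by a rapidly converging multiplicative iteration.

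Kernels that couple primal and dual variables are due to Sherman [S17]; matrix versions appear in [JT23]. Inequality (6) below is the relaxed relative Lipschitz condition of [JT23]. For $r=1$, the covering part of our kernel is close to the relative-entropy kernel discussed in [DK26]. The inner iteration is a form of generalized iterative scaling [DR72], and the proof of (12) follows the entropic-independence argument of [AJKPV22].

## 2. The algorithm

Rescale the variables so that $\operatorname{tr}P_j=1$. Operations on vectors are entrywise, $\|\cdot\|$ is the operator norm, and $\partial_j=\partial/\partial x_j$. Set
$$\varepsilon=\varepsilon_0/20,\quad K=\lceil2\log_2(1000nd/\varepsilon)\rceil,\quad \Lambda=3K,\quad \alpha=1/\Lambda,\quad q=1-\alpha,$$
$$\delta=2^{-K},\quad \xi=2^{-\Lambda},\quad \sigma=\varepsilon/n,\quad w=100r\Lambda,\quad \gamma=1/150,\quad T=\lceil40000\,rK^2/\varepsilon\rceil.$$
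For crude estimates put $R=2^{K/2}$. Both $nd/\varepsilon$ and $K$ are at most $R/1000$, the latter because $K\ge31$.

**Domain.** Let $X=\{x\ge\xi\mathbf1:P(x)\preceq4I\}$. This is a compact convex set containing $\xi\mathbf 1$. Let $U$ be the set of pairs $u=(x,p)$ with
$$x\in X,\qquad p=Y\oplus Z_1\oplus\dots\oplus Z_\ell\succ0,\qquad \operatorname{tr}p=1.$$
We abbreviate
$$y=x^q,\qquad s_j=\langle Y,P_j\rangle,\qquad z_i=\operatorname{tr}Z_i,\qquad M_i(x)=I+C_i(x+\sigma\mathbf1).$$
On $X$ we have $\sum_jx_j\le4m\le R$, so $2^{-1/6}\le x_j^{-\alpha}\le2$. Hence
$$x/2\le qy\le y\le2x,\qquad P(y)\preceq8I,\qquad M_i(x)^{-1}\preceq2M_i(y)^{-1}. \tag{1}$$

**Lagrangian and penalty.** Define
$$G(x)=(P(x)-I)\oplus\bigoplus_i\big(M_i(x)^{-1}-\tfrac12I\big),\qquad f(u)=\langle p,G(x)\rangle,$$
$$F(u)=(\nabla_xf(u),\,-G(x)),\qquad \Psi(x)=\operatorname{tr}\,(P(x)/2)^K.$$
With $\tilde Z(u)=\bigoplus_iM_i(x)^{-1}Z_iM_i(x)^{-1}$ and $\Pi(x)=K\delta P(x)^{K-1}$, we have on $U$
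$$\partial_jf=s_j-\langle\tilde Z,C_j\rangle,\qquad 0<\partial_j\Psi=\langle\Pi,P_j\rangle\le K2^K. \tag{2}$$
Positivity holds because $P_j\neq0$ and its range lies in that of $P(x)$. We regard $\nabla\Psi$ as having zero $p$-component.

**Kernel.** Let $H(p)=\operatorname{tr}(p\log p)$ and $\varphi_i(y)=\log\det M_i(y)-\log\det M_i(0)\ge0$. Define
$$S(x)=P(y)\oplus\bigoplus_i\Lambda\varphi_i(y)I_{r_i},\qquad h(u)=wH(p)-\langle p,S(x)\rangle.$$
Put $\omega_{ij}=y_j\operatorname{tr}(M_i(y)^{-1}C_{ij})$ for $j\ge1$, and $\omega_{i0}=\operatorname{tr}(M_i(y)^{-1}M_i(0))$. Then
$$\sum_{j=0}^n\omega_{ij}=r_i,\qquad -x_j\partial_jh=q\Big(s_jy_j+\Lambda\sum_iz_i\omega_{ij}\Big). \tag{3}$$

**Procedure Solve(θ).** The input is $\theta=(-c,\Theta)$, with $c\ge0$ and $\Theta$ symmetric and block diagonal. Define
$$p(x)=\frac{e^{(S(x)+\Theta)/w}}{\operatorname{tr}e^{(S(x)+\Theta)/w}},\quad a_j(x)=x_j(c_j+\partial_j\Psi(x)),\quad b_j(x)=\delta-x_j(\partial_jh)(x,p(x)).$$
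Start at $x=\xi\mathbf1$ and repeat $36K^3$ times
$$x\leftarrow x^+:=x\,\big(b(x)/a(x)\big)^{1/K}.$$
Return $(x,p(x))$.

**Main loop.** Set $u^{-1}=u^0=\mathrm{Solve}(0)$. For $k=0,\dots,T-1$, set $u^{k+1}=\mathrm{Solve}(\theta^k)$, where
$$\theta^k=\nabla h(u^k)-\tfrac13\big(\nabla h(u^k)-\nabla h(u^{k-1})\big)-\gamma\big(2F(u^k)-F(u^{k-1})\big). \tag{4}$$

**Output.** Form
$$\bar x=\frac1T\sum_{k=1}^Tx^k,\quad \hat Y=\tfrac43\Pi(x^0)+\sum_{k=1}^T\big(\gamma Y^k+\Pi(x^k)\big),\quad \hat Z=\gamma\sum_{k=1}^T\tilde Z(u^k).$$
If $\operatorname{tr}\hat Y<\operatorname{tr}\hat Z$, return $(\hat Y,\hat Z)$. Otherwise return $(\bar x+\sigma\mathbf1)/(1-8\varepsilon)$.

The number of iterations is $O(TK^3)=O(rK^5/\varepsilon)$. It remains to prove correctness.

## 3. Preliminaries

Write $D_\psi(u',u)=\psi(u')-\psi(u)-\langle\nabla\psi(u),u'-u\rangle$. This equals $\int_0^1(1-t)\psi''\,dt$, with the second derivative taken along $u+t(u'-u)$. The three-point identity is
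$$\langle\nabla\psi(u)-\nabla\psi(u^-),u-v\rangle=D_\psi(v,u)+D_\psi(u,u^-)-D_\psi(v,u^-). \tag{5}$$

Put $D=D_h$ and $\mathrm{KL}=D_H$. For vectors and scalars, $\mathrm{KL}(b,a)=\sum_j(b_j\log(b_j/a_j)-b_j+a_j)$, omitting coordinates where both vanish. This function is jointly convex and homogeneous, hence subadditive.

**Lemma 2.** Let $Y,Y'\succ0$, and let $V,\dot Y$ be symmetric. Let $N_j\succeq0$ with $N=\sum_jN_j\preceq\kappa I$. Put $E=\nabla^2H(Y)[\dot Y,\dot Y]$.

- **(a)** $(\sum_j\eta_jN_j)^2\preceq\kappa\sum_j\eta_j^2N_j$ for real $\eta_j$.
- **(b)** $\langle\dot Y,V\rangle^2\le E\,\langle Y,V^2\rangle$.
- **(c)** $\sum_j\mathrm{KL}(\langle Y',N_j\rangle,\langle Y,N_j\rangle)\le\kappa\,\mathrm{KL}(Y',Y)$.
- **(d)** If $\operatorname{tr}Y=\operatorname{tr}Y'=1$, $\lambda>0$ and $\lambda\|V\|\le1$, then $\langle Y'-Y,V\rangle\le\mathrm{KL}(Y',Y)/\lambda+\lambda\langle Y,V^2\rangle$.
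- **(e)** $\operatorname{tr}(\sum_j\tau_jN_j)^K\le\sum_j\tau_j^K\langle N^{K-1},N_j\rangle$ for $\tau_j\ge0$.

*Proof.* (a) The matrix $\sum_j\begin{pmatrix}\eta_j^2N_j&\eta_jN_j\\ \eta_jN_j&N_j\end{pmatrix}$ is positive semidefinite. Increase its lower right block to $\kappa I$ and take the Schur complement.

(b) In an eigenbasis of $Y$, $E=\sum_{k,l}\dot Y_{kl}^2/L_{kl}$, where $L_{kl}$ is the logarithmic mean of the $k$-th and $l$-th eigenvalues. Apply Cauchy–Schwarz, and bound the logarithmic mean by the arithmetic mean.

(c) Discard the zero $N_j$. Take $\eta_j=\langle\dot Y,N_j\rangle/\langle Y,N_j\rangle$ and $V=\sum_j\eta_jN_j$. Then (a) and (b) give $\sum_j\langle\dot Y,N_j\rangle^2/\langle Y,N_j\rangle\le\kappa E$. Integrate along the segment from $Y$ to $Y'$.

(d) The Gibbs variational principle and the Golden–Thompson inequality give
$$\lambda\langle Y',V\rangle-\mathrm{KL}(Y',Y)\le\log\operatorname{tr}e^{\log Y+\lambda V}\le\log\langle Y,e^{\lambda V}\rangle.$$
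Now use $e^t\le1+t+t^2$ on $[-1,1]$.

(e) Let $B$ be the vertical stack of the $N_j^{1/2}$, and let $\Omega=\bigoplus_j\tau_jI$. The Lieb–Thirring inequality gives
$$\operatorname{tr}(B^\top\Omega B)^K=\operatorname{tr}(\Omega^{1/2}BB^\top\Omega^{1/2})^K\le\operatorname{tr}\big(\Omega^K(BB^\top)^K\big)=\langle N^{K-1},B^\top\Omega^KB\rangle.\qquad\blacksquare$$

## 4. The kernel dominates the Lagrangian

**Lemma 3.** On $U$, $\ \tfrac12|\partial_jf|\le-\partial_jh\le2\Lambda r/\sigma$.

*Proof.* Since $Z_i\preceq z_iI$ and $M_i\succeq I$, (2) gives
$$|\partial_jf|\le s_j+\sum_iz_i\operatorname{tr}(M_i(x)^{-1}C_{ij}).$$
The first inequality follows from (1), (3) and $\Lambda\ge2$. For the second, use (1) and (3) with $s_j\le\operatorname{tr}Y$, $\sigma C_{ij}\preceq M_i(y)$ and $\operatorname{tr}p=1$. ∎

**Lemma 4.** The function $h$ is convex on $U$. For all $u^-,u,v\in U$,
$$\langle F(u)-F(u^-),u-v\rangle\le48\,[D(v,u)+D(u,u^-)+D(v,u^-)]. \tag{6}$$

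*Proof.* Fix a point of $U$ and a direction $(\dot x,\dot p)$. Primes denote derivatives in this direction. Put $\eta=\dot x/x$, and split $E=H''=E_Y+\sum_iE_i$ by blocks. Define
$$\nu_i=\|M_i(x)^{-1/2}C_i(\dot x)M_i(x)^{-1/2}\|,$$
$$W_P=\langle Y,P(\dot x)^2\rangle,\qquad W_C=\sum_iz_i\nu_i^2,\qquad W=W_P+W_C.$$

*Packing part of $h$.* Let $Q=\sum_js_jy_j\eta_j^2$. Lemma 2(a,b) and (1) give $W_P\le8Q$ and $\langle\dot Y,P(y\eta)\rangle^2\le8E_YQ$. Since $2\sqrt{8E_YQ}\le\alpha Q/2+16\Lambda E_Y$,
$$-\langle Y,P(y)\rangle''=q\alpha Q-2q\langle\dot Y,P(y\eta)\rangle\ge\frac{W_P}{32\Lambda}-16\Lambda E_Y.$$

*Covering part of $h$.* Lemma 2(a) and (1) give
$$\nu_i^2\le\sum_{j\ge1}\eta_j^2x_j\operatorname{tr}(M_i(x)^{-1}C_{ij})\le4\sum_{j\ge1}\omega_{ij}\eta_j^2.$$
Let $N=qM_i(y)^{-1/2}C_i(y\eta)M_i(y)^{-1/2}$. We have $(\operatorname{tr}N)^2\le r\operatorname{tr}N^2$, and $\dot z_i^2\le z_iE_i$ by Lemma 2(b). Therefore
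$$-(\Lambda z_i\varphi_i(y))''=qz_i\sum_{j\ge1}\omega_{ij}\eta_j^2+\Lambda\big(z_i\operatorname{tr}N^2-2\dot z_i\operatorname{tr}N\big)\ge\frac{z_i\nu_i^2}8-r\Lambda E_i.$$

Adding both parts to $wE$ gives
$$h''\ge32\Lambda E+\frac W{32\Lambda}+\frac{W_C}{16}. \tag{7}$$
So $h$ is convex, and $D(v,u)\ge32\Lambda\,\mathrm{KL}(p_v,p)$ for $v=(x_v,p_v)$.

*Relative smoothness of $f$.* Since $M_i\succeq I$, we have $\|(M_i(x)^{-1})'\|\le\nu_i$ and $0\preceq(M_i(x)^{-1})''\preceq2\nu_i^2I$. Lemma 2(b) and (7) give
$$|f''|=|2\langle\dot p,G'\rangle+\langle p,G''\rangle|\le2\sqrt{EW}+2W_C\le32h''.$$
Thus $|D_f|\le32D$.

*Differences of $G$.* Let $V=G(x)-G(x^-)$, so that $\|V\|\le4$. Consider the point $(x_t,p_t)=u^-+t(u-u^-)$, for $t\in[0,1]$, with direction $u-u^-$. The packing block of $V$ is $P(\dot x)$. Its $i$-th covering block has norm at most $3\nu_i$, by the following two cases.

- If $\nu_i\le1/2$, both $M_i(x)$ and $M_i(x^-)$ lie between $(1-\nu_i)M_i(x_t)$ and $(1+\nu_i)M_i(x_t)$. Their inverses differ in norm by at most $2\nu_i/(1-\nu_i^2)\le3\nu_i$.
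- If $\nu_i>1/2$, it suffices that both inverses lie between $0$ and $I$.

Hence $t\langle p,V^2\rangle\le\langle p_t,V^2\rangle\le9W$. Integrating (7) gives $\langle p,V^2\rangle\le1728\Lambda\,D(u,u^-)$. Lemma 2(d) with $\lambda=1/(256\Lambda)$ now yields
$$\langle p_v-p,V\rangle\le8D(v,u)+8D(u,u^-). \tag{8}$$

Finally, $F=\nabla f-2(0,G)$. So the left side of (6) equals
$$\langle\nabla f(u)-\nabla f(u^-),u-v\rangle+2\langle p_v-p,V\rangle.$$
Apply (5) to $f$, then $|D_f|\le32D$ and (8). ∎

## 5. The backward step

**Proposition 5.** Let $\theta=(-c,\Theta)$ with $0\le c_j\le4\Lambda r/\sigma$. Then Solve(θ) returns a point $u=(x,p)\in U$. The residual $\rho=\nabla h(u)+\nabla\Psi(x)-\theta$ has $p$-component a multiple of $I$, and its $x$-components satisfy $0\le x_j\rho_j\le2\delta$. In particular,
$$\langle\rho,u-v\rangle\le2n\delta\qquad\text{for all }v\in U. \tag{9}$$

*Proof.* Define
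$$A(x)=\langle c,x\rangle+\Psi(x),\qquad \Phi(x)=w\log\operatorname{tr}e^{(S(x)+\Theta)/w}+\delta\sum_j\log x_j,\qquad J=A-\Phi.$$

**Step 1: the iterates stay in $X$.** For $x\in X$, (1)–(3) give
$$0<\partial_jA\le R^4=2^{2K},\qquad \|a\|_1\le4mR^4,\qquad b_j\ge\delta,\qquad \|b\|_1\le\Lambda r+1\le4Kr.$$
Therefore $x_j^+=x_j^{1-1/K}(b_j/\partial_jA)^{1/K}\ge\xi$. By Lemma 2(e) and $c\ge0$,
$$\Psi(x^+)\le\frac1K\sum_j\frac{b_j}{a_j}\,x_j\partial_j\Psi(x)\le\frac{\|b\|_1}K\le2^K. \tag{10}$$
So $P(x^+)\preceq4I$, and $x^+\in X$.

**Step 2: an entropy contraction.** In this step, primes mark quantities evaluated at a second point $x'\in X$, with $p=p(x)$ and $p'=p(x')$. Put
$$\Gamma(x,x')=\Phi(x)-\Phi(x')-\langle b',\log(x/x')\rangle.$$
We claim that
$$\mathrm{KL}(b',b)\le(1-\alpha/2)\,\Gamma(x,x'). \tag{11}$$
In particular, this will show $\Gamma\ge0$.

The definition of $p(x)$ gives
$$w\log\operatorname{tr}e^{(S(x)+\Theta)/w}=\langle p',S(x)+\Theta\rangle-wH(p')+w\,\mathrm{KL}(p',p).$$
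Subtract the same identity at $x=x'$ and use (3). This gives
$$\Gamma(x,x')=w\,\mathrm{KL}(p',p)+\sum_js_j'\,\mathrm{KL}(y_j',y_j)+\Lambda\sum_iz_i'\Gamma_i,$$
where $\Gamma_i=\varphi_i(y)-\varphi_i(y')-\sum_{j\ge1}\omega_{ij}'\log(y_j/y_j')$. On the other side, (3) and subadditivity give
$$\mathrm{KL}(b',b)\le q\sum_j\mathrm{KL}(s_j'y_j',s_jy_j)+q\Lambda\sum_i\mathrm{KL}(z_i'\omega_i',z_i\omega_i),$$
where $\omega_i=(\omega_{ij})_{j=0}^n$. We bound the two sums separately.

*Covering terms.* Add a coordinate $y_0=y_0'=1$, and let $\phi(y)=\log\det(y_0M_i(0)+\sum_{j\ge1}y_jC_{ij})$. This function is concave in $y$, with $y_j\,\partial\phi/\partial y_j=\omega_{ij}$. It is convex in $\log y$, because by Cauchy–Binet the determinant is a polynomial with nonnegative coefficients.

Take $\tau_j=\omega_{ij}'/\omega_{ij}$, with $0/0=1$. The two properties give
$$\phi(y')+\sum_{j\ge0}\omega_{ij}'\log\frac{y_j\tau_j}{y_j'}\le\phi(y\tau)\le\phi(y)+\sum_{j\ge0}\omega_{ij}(\tau_j-1)=\phi(y).$$
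That is,
$$\mathrm{KL}(\omega_i',\omega_i)\le\Gamma_i. \tag{12}$$
Using (3) and Lemma 2(c) with the single matrix $I$, we conclude
$$\mathrm{KL}(z_i'\omega_i',z_i\omega_i)=r_i\,\mathrm{KL}(z_i',z_i)+z_i'\,\mathrm{KL}(\omega_i',\omega_i)\le r\,\mathrm{KL}(Z_i',Z_i)+z_i'\Gamma_i.$$

*Packing terms.* Let $\bar y_j=y_j+y_j'$. The function
$$\psi(\mu,s)=(1+\alpha/2)\,\mu\log(\mu/s)+(1+2\Lambda)\,\bar y_j\,s\log s-\mu\log\mu$$
is convex on the cone $0<\mu\le\bar y_js$. Indeed, on that cone Young's inequality gives
$$\psi''\ge\mu\Big[(1+\alpha/2)\Big(\frac{\dot\mu}\mu-\frac{\dot s}s\Big)^2+(1+2/\alpha)\Big(\frac{\dot s}s\Big)^2-\Big(\frac{\dot\mu}\mu\Big)^2\Big]\ge0.$$
The inequality $D_\psi\big((s_j'y_j',s_j'),(s_jy_j,s_j)\big)\ge0$ reads
$$\mathrm{KL}(s_j'y_j',s_jy_j)\le(1+\alpha/2)\,s_j'\,\mathrm{KL}(y_j',y_j)+(1+2\Lambda)\,\bar y_j\,\mathrm{KL}(s_j',s_j).$$
By Lemma 2(c) with $N_j=\bar y_jP_j$ and $\kappa=16$, the last terms sum to at most $48\Lambda\,\mathrm{KL}(Y',Y)$.

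Now (11) follows from $q(1+\alpha/2)\le1-\alpha/2$ and $\max(48\Lambda,r\Lambda)\le w/2$.

**Step 3: linear convergence.** Apply the first inequality of (10) to $\Psi$, noting that $\sum_jx_j\partial_j\Psi=K\Psi$. Apply $\tau-1\le(\tau^K-1)/K$ to the linear term of $A$, using $c\ge0$. Together these give $A(x^+)-A(x)\le\sum_j(b_j-a_j)/K$. Hence, for every positive vector $g$,
$$A(x^+)-A(x)-\langle g,\log(x^+/x)\rangle\le\frac{\mathrm{KL}(g,b)-\mathrm{KL}(g,a)}K. \tag{13}$$

Let $x^*$ minimize $J$ on $X$, put $b^*=b(x^*)$, and define
$$\Delta(x)=A(x)-A(x^*)-\langle b^*,\log(x/x^*)\rangle=[J(x)-J(x^*)]+\Gamma(x,x^*).$$
Both summands on the right are nonnegative. So (11) gives $\mathrm{KL}(b^*,b)\le(1-\alpha/2)\Delta(x)$.

With $\tau=x^*/x$, convexity of $A$ gives
$$\Delta(x)\le\sum_j\big[a_j(1-\tau_j)+b_j^*\log\tau_j\big]\le\mathrm{KL}(b^*,a).$$
The last step maximizes over each $\tau_j>0$. Taking $g=b^*$ in (13), we obtain
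$$\Delta(x^+)\le\Big(1-\frac\alpha{2K}\Big)\Delta(x)=\Big(1-\frac1{6K^2}\Big)\Delta(x).$$
Initially $\Delta\le\|a\|_1+\|b^*\|_1\log(4m/\xi)\le R^5$. After $36K^3$ steps, $\Delta\le R^5e^{-6K}\le R^{-10}$.

**Step 4: the residual.** Take $g=b$ in (13) and use $\Gamma(x^+,x)\ge0$. This gives
$$\mathrm{KL}(b,a)\le K\,[J(x)-J(x^+)]\le K\Delta(x).$$
At the returned point, therefore,
$$(a_j-b_j)^2\le2\max(a_j,b_j)\,\mathrm{KL}(b,a)\le2R^5KR^{-10}\le R^{-4}=\delta^2.$$
Thus $x_j\rho_j=a_j-b_j+\delta\in[0,2\delta]$. The $p$-component of $\rho$ is $w(\log p+I)-S(x)-\Theta$, which is a multiple of $I$ by the definition of $p(x)$. ∎

## 6. Proof of Theorem 1

Superscripts denote evaluation at $u^k$.

**Every call is admissible.** The negative inertia lets us rewrite (4) as
$$\theta^k=\tfrac23(\nabla h-3\gamma F)^k+\tfrac13(\nabla h+3\gamma F)^{k-1}.$$
By Lemma 3, the $x$-components of both brackets lie in $[-4\Lambda r/\sigma,0]$. So Proposition 5 applies inductively to every call. Let $\rho^k$ be the residual of the call that produced $u^k$.

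**The merit function.** Put
$$e^k=(\gamma F+\tfrac13\nabla h)^k-(\gamma F+\tfrac13\nabla h)^{k-1},$$
so that $e^0=0$. Equation (4) becomes
$$\gamma F^{k+1}+\nabla\Psi^{k+1}=\rho^{k+1}+e^{k+1}-e^k-\tfrac43(\nabla h^{k+1}-\nabla h^k). \tag{14}$$
Add $\gamma$ times (6) to one third of (5) for $h$. Since $48\gamma\le1/3$, the inertia cancels the term $D(v,u^{k-1})$:
$$\langle e^k,u^k-v\rangle\le\tfrac23\big[D(v,u^k)+D(u^k,u^{k-1})\big]\qquad(v\in U). \tag{15}$$
In particular,
$$L_k:=\tfrac43D(v,u^k)-\langle e^k,u^k-v\rangle+\tfrac23D(u^k,u^{k-1})\ge0.$$
Pair (14) with $u^{k+1}-v$. Use (9) for the residual and (5) for the last term. Bound $\langle e^k,u^k-u^{k+1}\rangle$ by (15) at the point $u^{k+1}$. The result is
$$\langle\gamma F^{k+1}+\nabla\Psi^{k+1},\,u^{k+1}-v\rangle\le2n\delta+L_k-L_{k+1}. \tag{16}$$

**Lower bound on the left side of (16).** Take $v=(\xi\mathbf1,p_v)\in U$ with $p_v$ arbitrary. For $M=M_i(x)$ we have $C_i(x)\preceq M-I$ and $2(M^{-1}-I/2)^2\succeq0$. Hence
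$$M^{-1}-\tfrac12I+M^{-1}C_i(x)M^{-1}\preceq2M^{-1}-M^{-2}-\tfrac12I\preceq M^{-2}.$$
It follows that $\langle\nabla_xf,x\rangle-f\ge\operatorname{tr}Y-\operatorname{tr}\tilde Z$. Since $\partial_jf\le1$ and $\xi\le\delta$,
$$\langle F(u),u-v\rangle\ge\langle p_v,G(x)\rangle+\operatorname{tr}Y-\operatorname{tr}\tilde Z-n\delta. \tag{17}$$
Also, $\lambda^K\ge\lambda^{K-1}-1$ for all $\lambda\ge0$. Apply this to the eigenvalues of $P(x)$ and use (2):
$$\langle\nabla\Psi(x),x-\xi\mathbf1\rangle\ge\operatorname{tr}\Pi(x)-(mK+n)\delta. \tag{18}$$
The error terms in (16)–(18) total at most $(4n+mK)\delta\le\gamma\varepsilon$.

**The initial value.** On $X$ we have $M_i(y)\preceq(1+8m/\sigma)M_i(0)$, so $0\le\varphi_i(y)\le rK/2$. Also $-K/2\le-\log d\le H(p)\le0$. Thus $-152rK^2\le h\le0$ on $U$.

Since $\nabla h^0=\rho^0-\nabla\Psi^0$, inequalities (9) and (18) give
$$D(v,u^0)=h(v)-h(u^0)+\langle\rho^0-\nabla\Psi^0,u^0-v\rangle\le152rK^2+1-\operatorname{tr}\Pi(x^0).$$
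Therefore $L_0+\tfrac43\operatorname{tr}\Pi(x^0)\le204rK^2\le\gamma\varepsilon T$.

Sum (16) over $k=0,\dots,T-1$ and insert (17) and (18). Use convexity of $x\mapsto\langle p_v,G(x)\rangle$, and take the supremum over $p_v$. This gives
$$\gamma T\,\lambda_{\max}(G(\bar x))+\operatorname{tr}\hat Y-\operatorname{tr}\hat Z\le2\gamma\varepsilon T. \tag{19}$$

**Dual feasibility.** Sum the $x_j$-component of (14) over $k$. Using (2) and $\nabla h^0=\rho^0-\nabla\Psi^0$, we get
$$\langle\hat Y,P_j\rangle-\langle\hat Z,C_j\rangle=\tfrac43\rho_j^0+\sum_{k=1}^T\rho_j^k+(\gamma\partial_jf-\partial_jh)(u^T)+(-\gamma\partial_jf-\tfrac13\partial_jh)(u^{T-1}).$$
Every term on the right is nonnegative, by Proposition 5 and Lemma 3. So if $\operatorname{tr}\hat Y<\operatorname{tr}\hat Z$, outcome (b) holds.

**Primal feasibility.** Otherwise (19) gives $G(\bar x)\preceq2\varepsilon I$. The packing block, together with $P(\sigma\mathbf 1)\preceq\varepsilon I$, gives $P(\bar x+\sigma\mathbf1)\preceq(1+3\varepsilon)I$. The covering blocks give
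$$C(\bar x+\sigma\mathbf1)\succeq\Big(\frac2{1+4\varepsilon}-1\Big)I\succeq(1-8\varepsilon)I.$$
Since $\varepsilon\le1/20$, we have $(1+3\varepsilon)/(1-8\varepsilon)\le1+20\varepsilon=1+\varepsilon_0$. So the returned point satisfies (a). ∎
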